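# Skew-product renormalization and the Talbot effect for polygonal vortex filaments

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the binormal flow by continuity from smooth closed curves to a scale-critical class that contains the polygons. If the initial curve is an equilateral polygon, then the curve at time $t$ carries a commuting pair of ${\rm SU}(2)$ skew-product maps whose rotation number is proportional to $t$. Using this pair, we prove the conjecture of de la Hoz and Vega that a regular polygon evolves into a skew polygon, described by Gauss sums, at every rational time. We also estimate the regularity at irrational times, and we show that the path of a corner converges to Riemann's non-differentiable function.

## 1. Introduction

We study the binormal flow, or vortex filament equation,
$$X_t=X_s\wedge X_{ss},\qquad |X_s|=1, \tag{1.1}$$
for closed curves of length $2\pi$ in $\mathbb R^3$. We write $T=X_s$. The equation is integrable [2,3], and every smooth closed curve generates a unique smooth solution for all $t\in\mathbb R$ [4].

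The example behind this work is a polygon. Jerrard and Smets [12] observed numerically that polygons reappear at later times. For a regular polygon, de la Hoz and Vega [11] conjectured that the curve at each rational time is a skew polygon given by quadratic Gauss sums. Their argument uses Galilean invariance and *assumes* that a unique solution exists. They also found numerically that the path of a corner approaches Riemann's function as the number of sides grows.

The difficulty is that a corner is critical for the scaling of (1.1). Generalized solutions exist for all closed rectifiable curves, and they are unique while a smooth embedded solution exists [12]. Continuous dependence up to reparametrization was proved in [10] at sufficiently regular curves. A single corner was treated in [8]. Banica and Vega [16,17] constructed solutions for infinite polygonal lines with decaying angles, and obtained a Talbot effect and Riemann's function in that setting. The decay condition excludes closed polygons. Chamizo and de la Hoz [18] proved the angle formula for the conjectured polygons. We know of no earlier proof that these polygons are produced by the flow.

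We use the language of commuting pairs from Koch's renormalization of the almost Mathieu operator [15]. There a skew-product map $G$ is paired with the period map $F$, and fine scales are described by the products $G^qF^{-p}$ associated with a continued fraction. We find such a pair on the vortex filament at each time. At rational times the continued fraction terminates, and this forces the filament to be a polygon. At irrational times it controls the tangent scale by scale. As in [15], a reversing symmetry removes an ambiguity, which here is the choice of parametrization.

To state the results, let $\mathcal C$ be the set of Lipschitz maps $X:\mathbb R/2\pi\mathbb Z\to\mathbb R^3$ with $|T|=1$ a.e., equipped with the $H^1$ topology. A *shift* of $X$ is a curve $X(\cdot+c)$. Smooth curves are dense in $\mathcal C$: mollify, perturb to an immersion, rescale, and reparametrize.

We identify $u\in\mathbb C^3$ with the matrix $-\frac i2\sigma_u$, where $\sigma_u=\sum u_j\sigma_j$ and the $\sigma_j$ are the Pauli matrices. Then $[u,v]=u\wedge v$. Real and imaginary parts always refer to vectors in $\mathbb C^3$. Let $\Phi(s',s;z)$ be the transfer matrix from $s$ to $s'$ for
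$$\psi_s=zT\psi,\qquad z\in\mathbb C. \tag{1.2}$$
Put $M(s,z)=\Phi(s+2\pi,s;z)$ and $\Delta(z)={\rm tr}\,M(s,z)$. Let $\mu(z)$ be an eigenvalue of $M(s,z)$ of largest modulus. Define
$$\mathcal E(z)=\pi\,{\rm Im}\,z-\log|\mu(z)|\quad({\rm Im}\,z>0),\qquad \mathcal E(X)=\limsup_{\kappa\to\infty}\mathcal E(i\kappa). \tag{1.3}$$
We call $\mathcal E(X)$ the *energy*. It is finite for polygons whose exterior angles are less than $\pi$, and whenever $T\in H^{1/2}$; see Section 2.

**Theorem 1.1.** *Let $X^0\in\mathcal C$ have finite energy. There are curves $X(t)\in\mathcal C$, $t\in\mathbb R$, unique up to shifts, with the following property. If $X^{(m)}$ are smooth solutions of (1.1) with $X^{(m)}(0)\to X^0$, and if $t_m\to t$, then suitable shifts of $X^{(m)}(t_m)$ converge to $X(t)$ in $\mathcal C$.*

*Up to shifts, $X(t)$ is continuous in $t$. Its function $\Delta$ does not depend on $t$. For every smooth vector field $\phi$ on $\mathbb R^3$,*
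$$\frac d{dt}\oint\phi(X)\cdot T\,ds=-\oint T\cdot(T\cdot\nabla)\,{\rm curl}\,\phi(X)\,ds. \tag{1.4}$$

Equation (1.4) is the weak form of (1.1) introduced in [12]. The shifts cannot be omitted, even for smooth $X^0$ [10].

Now let $X^0$ be a closed polygon with $N$ sides of length $\ell=2\pi/N$ and exterior angles less than $\pi$. Put $P=\ell$ if it is a regular convex planar polygon, and $P=2\pi$ otherwise. The *torsion angle* of a side is the angle of the rotation about that side which takes the binormal at its first vertex to the binormal at its second. Our main result is this.

**Theorem 1.2.** *Let $\alpha=2Nt/P$.*

*(a) If $\alpha=p/q$ in lowest terms, then $X(t)$ is a polygon with $Nq$ sides of length $\ell/q$. Some of its exterior angles may vanish.*

*(b) If in addition $X^0$ is regular, then all exterior angles of $X(t)$ equal $\rho$, and its sides can be labeled consecutively so that the torsion angles are $\delta_j$, where*
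$$\cos^q\frac\rho2=\cos\frac\pi N,\qquad \delta_j\equiv\frac{2\pi\bar p\,(j+\epsilon)}q\pmod{2\pi}. \tag{1.5}$$
*Here $p\bar p\equiv1\pmod q$, with $\epsilon=0$ for odd $q$ and $\epsilon=\frac12$ for even $q$.*

*(c) If $\alpha$ is irrational, with continued fraction denominators $q_k$, then the mean oscillation of $T(\cdot,t)$ on any interval of length at most $1/q_k$ is at most $Cq_k^{-1/2}$. The constant $C$ depends only on $X^0$. There is no interval on which $T(\cdot,t)$ belongs to $H^{1/2}$.*

For a regular polygon and $t=2\pi p_0/(N^2q_0)$ we have $\alpha=2p_0/q_0$. Completing the square shows that the $\delta_j$ are the phase differences of consecutive nonzero Gauss sums $\sum_{l=0}^{q_0-1}e^{2\pi i(ml-p_0l^2)/q_0}$. So (b) is the conjecture of [11]. For instance, at $\alpha=\frac12$ a triangle has become a skew hexagon formed by six edges of a cube.

By (c), there are no corners at irrational times. By Campanato's criterion, the tangent is Hölder continuous with every exponent below $\frac12$ for almost every $t$, and with exponent $\frac12$ if $\alpha$ is of bounded type. Results of this kind for the linear Schrödinger equation can be found in [5].

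For the last theorem, place the regular polygon counterclockwise in the plane $x_3=0$, centered at the origin, with the vertex $X^0(0)$ on the positive $x_1$-axis.

**Theorem 1.3.** *For large $N$, smooth approximations with the dihedral symmetry of $X^0$ converge without shifts. Let $x_j(t)$ be the coordinates of the resulting point $X(0,t)$. Then, locally uniformly in $\tau$,*
$$\lim_{N\to\infty}N^2\Big[x_1(0)-x_1\Big(\frac{\tau}{N^2}\Big)+ix_3\Big(\frac{\tau}{N^2}\Big)\Big]=i\tau+\sum_{k\ne0}\frac{1-e^{-ik^2\tau}}{k^2}. \tag{1.6}$$

Uniqueness in Theorem 1.1 holds among limits of smooth solutions. We do not prove uniqueness among all solutions of (1.4), and we do not study the multifractality of $X(0,\cdot)$ for fixed $N$.

The proof of Theorem 1.1 uses the method of commuting flows of Killip and Vişan [14]. It is given in Sections 3 and 4, with three statements postponed to Section 7. Theorems 1.2 and 1.3 are proved in Sections 5 and 6.

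## 2. Some observations on the energy

Let $\psi\ne0$ solve (1.2), with $z=x+iy$. Its *direction* is the unit vector $n$ defined by $n\cdot u=\langle\psi,\sigma_u\psi\rangle/\|\psi\|^2$ for $u\in\mathbb R^3$. Differentiation gives
$$\partial_s\log\|\psi\|=\tfrac y2\,T\cdot n,\qquad n_s=x\,T\wedge n+y\big(T-(T\cdot n)n\big). \tag{2.1}$$
Therefore
$$|n_s|\le(|x|+|y|)\,|T-n|,\qquad \|\Phi(s',s;z)\|\le\exp\Big(\frac{|y|}2\int_s^{s'}|T|\Big)\quad(s\le s'). \tag{2.2}$$
The second bound does not require $|T|=1$.

If $y>0$ and $|\mu(z)|>1$, then (1.2) has solutions $\psi_\pm$ that are multiplied by $\mu^{\pm1}$ over a period. By (2.1), their directions satisfy
$$\oint|T\mp n_\pm|^2\,ds=4\,\mathcal E(z)/y. \tag{2.3}$$

Fix $X^0$ of finite energy. Let $\mathcal K$ be the set of curves in $\mathcal C$ that have the same function $\Delta$ as $X^0$. The next lemma recovers length from the growth of transfer matrices, an idea that also appears in [9].

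**Lemma 2.1.** *Let $Z^{(m)}\in\mathcal C$ be bounded, and suppose that their functions $\Delta$ converge pointwise to that of $X^0$. Then a subsequence converges in $\mathcal C$ to an element of $\mathcal K$.*

**Proof.** A subsequence converges uniformly, and its tangents converge weakly to a field with $|T|\le1$. The transfer matrices are equicontinuous in $s$, so they converge to those of $T$. Thus the limit has the same $\Delta$ as $X^0$. By (2.2), finite energy forces $\oint|T|=2\pi$. Hence $|T|=1$ a.e., and the tangents converge in $L^2$. ∎

Consider a polygon with exterior angles $\rho_j$. The transfer matrix across a side of length $\ell_j$ is $e^{-iz\ell_j/2}Q_j+e^{iz\ell_j/2}(1-Q_j)$, where $Q_j=\frac12(1+\sigma_{T_j})$. The trace of the cyclic product of the projections $Q_j$ has modulus $\prod\cos(\rho_j/2)$. So if all $\rho_j<\pi$, then
$$\mathcal E(z)\to-\sum_j\log\cos\frac{\rho_j}2\qquad\text{as }{\rm Im}\,z\to\infty,\ \text{uniformly in }{\rm Re}\,z. \tag{2.4}$$

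**Proposition 2.2.** *Assume that $\|T(\cdot+h)-T\|_2^2=O(|h|)$. Assume also that either $T$ has vanishing mean oscillation, or $T\cdot e\ge c>0$ for some smooth periodic unit field $e$. Then $\mathcal E(X)<\infty$. If $T\in H^{1/2}$, then $\mathcal E(X)=0$.*

This covers all piecewise $C^2$ curves without cusps. The proof is in Section 7.

## 3. The approximation problem

We compare (1.1) with flows that are ordinary differential equations on Lipschitz curves.

### 3.1. A smoothed tangent

Suppose that $|\mu(z)|>1$. Let $\Pi_\pm(s)$ be the spectral projections of $M(s,z)$ for the eigenvalues $\mu^{\pm1}$. Define a periodic $\mathbb C^3$-valued function by
$$\Sigma_z=-\frac i2(\Pi_+-\Pi_-)=-\frac i2\,\frac{2M-\Delta}{\mu-\mu^{-1}}.\qquad\text{Then}\quad\partial_s\Sigma_z=z\,T\wedge\Sigma_z. \tag{3.1}$$

**Lemma 3.1.** *If $y={\rm Im}\,z>0$, $|\mu(z)|\ge2$ and $\mathcal E(z)\le E$, then*
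$$\|\Pi_\pm\|_\infty+\|\Sigma_z\|_\infty\le C,\qquad\|\Sigma_z-T\|_2\le Cy^{-1/2},$$
*where $C$ depends only on $E$.*

The proof is in Section 7.

### 3.2. A family of flows

We say that a variation $\dot X$ has *Lax matrix* $V(s,\lambda)$ if $V$ is periodic in $s$ and $\lambda\dot T=V_s-[\lambda T,V]$. In that case
$$\dot\Phi(s',s)=V(s')\Phi-\Phi V(s),\qquad\dot M=[V,M],\qquad\dot\Delta=0,\qquad\dot\Sigma_\lambda=[V(\lambda),\Sigma_\lambda]. \tag{3.2}$$
On smooth curves in $\mathcal C$, the field $\mathcal V(X)=T\wedge T_s$ has Lax matrix $V_\infty=\lambda\,T\wedge T_s-\lambda^2T$.

For $z$ with $\kappa={\rm Im}\,z>0$, put $c_z=i\kappa^3/z$ and
$$\mathcal W_z(X)={\rm Re}\,\frac{c_z\Sigma_z}z,\qquad V_z(\lambda)=\frac\lambda2\Big(\frac{c_z\Sigma_z}{z-\lambda}+\frac{\bar c_z\bar\Sigma_z}{\bar z-\lambda}\Big). \tag{3.3}$$
By (3.1), the equation $X_t=\mathcal W_z(X)$ gives $T_t=T\wedge{\rm Re}(c_z\Sigma_z)$, and $V_z$ is a Lax matrix for $\mathcal W_z$. These fields are continuous-time relatives of the bicycle transformation [13].

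**Lemma 3.2.** *The field $\mathcal W_z$ generates a global flow $S_z^t$ on $\{X\in\mathcal C:|\mu(z)|\ge2\}$. This flow is continuous in $H^1$, and it preserves $\Delta$ and smoothness. The flows $S_z$ commute with each other and map smooth solutions of (1.1) to smooth solutions.*

**Proof.** By (3.1), $\mathcal W_z$ is an analytic vector field on the open set of Lipschitz curves with $|\mu(z)|>1$. Its local flow preserves $|T|$ pointwise. It preserves $\Delta(\lambda)$ by (3.2), and by continuity this includes $\lambda=z,\bar z$.

On the stated set, $\Sigma_z$ is bounded and is a Lipschitz function from $T\in L^1$ to $L^\infty$. This gives global existence and continuity in $H^1$. Smoothness persists because $\Sigma_z$ has one more derivative than $T$, so that the equation for $\partial_s^kT$ is linear in its highest derivative.

For $z\ne w$, equation (3.2) gives
$$D\mathcal W_w[\mathcal W_z]=\frac12{\rm Re}\Big(c_zc_w\frac{\Sigma_z\wedge\Sigma_w}{z-w}+\bar c_zc_w\frac{\bar\Sigma_z\wedge\Sigma_w}{\bar z-w}\Big).$$
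This is symmetric in $z$ and $w$, so the flows commute. Similarly, for smooth $X\in\mathcal C$ and $\Sigma=\Sigma_z$,
$$D\mathcal W_z[\mathcal V]={\rm Re}\,c_z\big((T\wedge T_s)\wedge\Sigma-z\,T\wedge\Sigma\big),$$
$$D\mathcal V[\mathcal W_z]={\rm Re}\,c_z\big((T\wedge\Sigma)\wedge T_s+T\wedge(T\wedge\Sigma)_s\big).$$
These agree by (3.1), the Jacobi identity, and $|T|=1$. Thus $\mathcal V(S_z^tX)$ solves the linearization of the flow $S_z$, and so it equals $DS_z^t(X)\,\mathcal V(X)$. This proves the last claim. ∎

### 3.3. The comparison

Choose real numbers $\lambda_1,\dots,\lambda_k$ and lift a curve to
$$Y(s)=\big(X(s),M(s,\lambda_1),\dots,M(s,\lambda_k)\big)\in\mathbb R^3\times{\rm SU}(2)^k.$$
An *observable* is a function
$$O(X)=\oint\phi(Y)\cdot T\,ds,$$
where $\phi$ is smooth, compactly supported, and $\mathbb R^3$-valued. Observables are continuous on $\mathcal C$ and invariant under shifts.

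**Lemma 3.3.** *Every curve in $\mathcal K$ has a nonzero observable. Two curves in $\mathcal K$ on which all observables agree differ by a shift.*

This too is proved in Section 7.

**Lemma 3.4.** *Along every smooth solution $X$ of (1.1) we have $|\frac d{dt}O(X)|\le C_O$. If moreover $\kappa\ge1$, $|\mu(i\kappa)|\ge2$ and $\mathcal E(i\kappa)\le E$, then*
$$\big|O(X(t))-O\big(S_{i\kappa}^tX(0)\big)\big|\le C_{O,E}\,|t|\,\kappa^{-1/2}. \tag{3.4}$$

**Proof.** For $u\in\mathbb R^3$, let $\hat u$ be the vector field on $\mathbb R^3\times{\rm SU}(2)^k$ with components $u$ and $\lambda_j[u,M_j]$. Then $Y_s=\hat T$. The expression $d\phi(\hat u)\cdot v-d\phi(\hat v)\cdot u$ is bilinear and antisymmetric in $u,v$. So it equals $g\cdot(v\wedge u)$ for a smooth, compactly supported $g$.

Consider a variation $\dot X=v$ with Lax matrix $\lambda v+R(\lambda)$, and suppose that $T\wedge v=-w_s$. By (3.2), $\dot Y=\hat v+O(\max_j|R(\lambda_j)|)$. Integrating the term $\phi\cdot v_s$ by parts, we get
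$$\dot O=\oint g(Y)\cdot(T\wedge v)\,ds+O\big(\max_j\|R(\lambda_j)\|_1\big).$$
A second integration by parts yields
$$|\dot O|\le C_O\big(\|w\|_1+\max_j\|R(\lambda_j)\|_1\big). \tag{3.5}$$
For $v=\mathcal V$ we can take $w=T$ and $R=-\lambda^2T$. This proves the first claim.

Next put $a=\kappa\,{\rm Im}\,\Sigma_{i\kappa}$ and $b={\rm Re}\,\Sigma_{i\kappa}$. Then
$$\mathcal W_{i\kappa}=a,\qquad T\wedge a=-b_s,\qquad V_{i\kappa}=\frac{\kappa^2}{\kappa^2+\lambda^2}(\lambda a-\lambda^2b).$$
The path $t'\mapsto S_{i\kappa}^{t-t'}X(t')$ joins $S_{i\kappa}^tX(0)$ to $X(t)$. By Lemma 3.2, $\Delta$ is constant along it, and its velocity is $v=\mathcal V-a$. For this velocity we have $w=T-b$. Also $R=-\lambda^2w+O(\kappa^{-1})$, since $|a|\le C\kappa$ and $|b|\le C$. Lemma 3.1 gives $\|w\|_1\le C\kappa^{-1/2}$, so (3.4) follows from (3.5). ∎

## 4. Proof of Theorem 1.1

Assume Lemmas 3.1 and 3.3, and put $E=\mathcal E(X^0)+1$. If $\kappa$ is large, then (3.4) applies to $X^{(m)}$ for all sufficiently large $m$. Since $S_{i\kappa}^t$ is continuous,
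$$\limsup_{m\to\infty}\big|O(X^{(m)}(t_m))-O(S_{i\kappa}^tX^0)\big|\le C_{O,E}\,|t|\,\kappa^{-1/2}.$$
Hence both of the following limits exist, and they agree:
$$\lim_{m\to\infty}O(X^{(m)}(t_m))=\lim_{\kappa\to\infty}O(S_{i\kappa}^tX^0). \tag{4.1}$$
The right side does not involve the approximating sequence.

Next we show that the curves do not escape to infinity. We claim that for some $\eta>0$ and all large $m$, the point $X^{(m)}(0,t)$ moves by at most $10$ during any time interval of length $\eta$.

If not, then along a subsequence it moves by more than $10$ between times $t'_m$ and $t''_m$ with $t'_m-t''_m\to0$. Translate the solutions so that $X^{(m)}(0,t'_m)=0$. By Lemma 2.1, we may assume that $X^{(m)}(t'_m)$ converges to some $Z\in\mathcal K$, which lies in the ball $|x|\le\pi$. By Lemma 3.3 there is an observable with $O(Z)\ne0$, and we can cut it off outside $|x|\le4$. Then $O(X^{(m)}(t''_m))=0$, which contradicts the first part of Lemma 3.4.

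So $X^{(m)}(t_m)$ is bounded. By Lemma 2.1 it is precompact, with limit points in $\mathcal K$. By (4.1) and Lemma 3.3, all limit points, for all approximating sequences, are shifts of one curve. We call this curve $X(t)$.

Continuity in $t$ follows by a diagonal argument. For smooth solutions, (1.4) is an integration by parts, using $X_t\wedge T=T_s$. Both integrals in (1.4) are continuous on $\mathcal C$ and invariant under shifts. So the time-integrated form of (1.4) passes to the limit. This proves Theorem 1.1. ∎

We record one more consequence:
$$S_{i\kappa}^tX^0\to X(t)\quad\text{up to shifts, as }\kappa\to\infty. \tag{4.2}$$
Indeed, these curves lie in $\mathcal K$, and their observables converge to those of $X(t)$. They stay bounded because one of the limiting observables is nonzero. So Lemmas 2.1 and 3.3 apply.

## 5. Commuting pairs

The goal of this section is Theorem 1.2. Fix $t$, choose a parametrization of $X(t)$, and let $T$ be its tangent.

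### 5.1. The pair

A skew-product map $H=(\gamma,B)$ acts on $\mathbb R\times\mathbb C^2$ by $H(s,y)=(s+\gamma,B(s)y)$. Here $B:\mathbb R\to{\rm SU}(2)$ is Lipschitz. We call $H$ a *symmetry of weight* $\omega\in\mathbb R$ if
$$T(s+\gamma)=B(s)T(s)B(s)^{-1},\qquad B_s=\omega BT\qquad\text{a.e.} \tag{5.1}$$
Symmetries form a group, and both translations and weights add under composition. A symmetry of weight $\omega$ maps the graph of a solution of (1.2) at $z$ to the graph of a solution at $z+\omega$. Invariant fields like $T$ also occur in the study of ${\rm SU}(2)$ cocycles of nonzero degree [6,7].

**Lemma 5.1.** *There is a symmetry $F=(P,\Theta)$ of weight $0$, and a symmetry $G=(2Nt,W)$ of weight $N$.*

The existence of $G$ is a rigorous form of the Galilean invariance used in [11].

**Proof.** If $P=2\pi$, take $\Theta=1$. For a regular polygon, let $\Theta$ be a lift to ${\rm SU}(2)$ of its rotation by $2\pi/N$. The flows $S_{i\kappa}$ commute with rotations and shifts. So the relation $T(s+\ell)=\Theta T(s)\Theta^{-1}$ passes from $X^0$ to $X(t)$ by (4.2).

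To construct $G$, we may assume that $X^0$ has its vertices at $s\in\ell\mathbb Z$. Its transfer matrix across a side at $z=N$ is $-1$. Hence $\Phi(s,0;N)$ commutes with the tangent of $X^0$ at $s$, and $\Delta(N)=\pm2$. Since $M(s,N)$ is unitary, $M(s,N)=\pm1$ for every curve in $\mathcal K$.

Let $z=N+i\kappa$ with $\kappa$ large, and let $\tilde T$ be the tangent of $S_z^tX^0$. By (3.2), there is a function $\Psi(s,t)\in{\rm SU}(2)$ with
$$\Psi_s=N\tilde T\Psi,\qquad\Psi_t=V_z(N)\Psi,\qquad\Psi(0,0)=1.$$
The field $T'=\Psi^{-1}\tilde T\Psi$ is periodic, and at time zero it is the tangent of $X^0$. Its transfer matrices are $\Psi(s')^{-1}\tilde\Phi(s',s;\lambda+N)\Psi(s)$. So its field $\Sigma'_{i\kappa}$ equals $\Psi^{-1}\tilde\Sigma_z\Psi$. Using $c_z\big(1+N/(z-N)\big)=\kappa^2$, we find
$$T'_t=\Psi^{-1}\big(\tilde T_t+[\tilde T,V_z(N)]\big)\Psi=T'\wedge{\rm Re}\big(\kappa^2\Sigma'_{i\kappa}\big).$$
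By uniqueness for this ordinary differential equation, $T'$ is the tangent of $S_{i\kappa}^tX^0$.

Now we compare the two flows. By (2.4), Lemma 3.1 applies on $\mathcal K$ throughout the disk of radius $\kappa/2$ about $i\kappa$. Cauchy's estimate for $\Sigma-T$ on this disk gives $\|\Sigma_z-\Sigma_{i\kappa}\|_2=O(\kappa^{-3/2})$. Also $c_z/z=-i\kappa+2N+O(\kappa^{-1})$. Therefore
$$\mathcal W_z(Z)-\mathcal W_{i\kappa}(Z)=2NZ_s+O(\kappa^{-1/2})\quad\text{in }L^2,\ \text{uniformly for }Z\in\mathcal K.$$
Apply this along the path $t'\mapsto S_z^{t'}S_{i\kappa}^{t-t'}X^0$, shifted by $-2Nt'$. Since the flows commute,
$$\big\|S_z^tX^0-(S_{i\kappa}^tX^0)(\cdot+2Nt)\big\|_2\le C|t|\,\kappa^{-1/2}.$$

Shift all functions as in (4.2), and let $\kappa\to\infty$. Then $T'\to T$ in $L^2$, and $\tilde T\to T(\cdot+2Nt)$ weakly. Along a subsequence, the equicontinuous functions $\Psi$ converge locally uniformly to some $W$. The identities $\tilde T=\Psi T'\Psi^{-1}$ and $\Psi_s=N\Psi T'$ become (5.1) for $G$. ∎

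The commutator of $F$ and $G$ has translation $0$ and weight $0$. So it is a constant matrix that commutes with all $T(s)$. The values of $T$ do not lie on one line, since otherwise $\Delta\equiv2$. Hence the commutator is $\pm1$, and $(F,G)$ is a commuting pair up to this sign, with rotation number $\alpha$.

Renormalizing the pair by the Euclidean algorithm produces, up to inversion, the maps
$$G^{q_k}F^{-p_k},\qquad\text{with translation }(q_k\alpha-p_k)P\text{ and weight }q_kN, \tag{5.2}$$
where $p_k/q_k$ are the convergents of $\alpha$.

### 5.2. Rational times

If $\alpha=p/q$, then the last map in (5.2) has the form $(0,B)$, with weight $\omega=qN$. By (5.1), $B(s)$ commutes with $T(s)$.

Let $J$ be a component of the open set $\{B\ne\pm1\}$. On $J$ we write
$$B=\exp(\vartheta e)=\cos\tfrac\vartheta2+2\sin\tfrac\vartheta2\;e,\qquad0<\vartheta<2\pi,\quad|e|=1.$$
Then $T=\chi e$ with $\chi(s)=\pm1$. The derivative $B_s=\omega\chi Be$ lies in the span of $1$ and $e$. This forces $e_s=0$ and $\vartheta_s=\omega\chi$.

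Suppose that $\chi$ is not a.e. constant. Then $|\int_{J'}\chi|<|J'|$ for some subinterval $J'$ of length at most $2\pi$. The transfer matrix across $J'$ is $\exp(ze\int_{J'}\chi)$. Applying (2.2) to the rest of the curve, we would get infinite energy. So $T$ is constant on $J$, and $|J|=2\pi/\omega=\ell/q$.

The set $\{B=\pm1\}$ has measure zero, because $B_s\ne0$ a.e. Thus the intervals $J$ tile the line. This proves (a).

Assume now that $X^0$ is regular. Let $h=\ell/q$, and denote the vertices by $s_j=s_0+jh$. Let $T_j$ be the tangent on $(s_j,s_{j+1})$. The maps $F$ and $G$ shift the index $j$ by $q$ and by $p$, respectively. They preserve exterior angles, since their matrix parts are continuous. So all exterior angles have the same value $\rho$. By (2.4) and the conservation of energy, $0<\rho<\pi$.

Let $b_j$ be the unit vector along $T_{j-1}\wedge T_j$. By (5.1),
$$b_{j+p}=W(s_j)\,b_j\,W(s_j)^{-1},\qquad W(s_{j+1})=W(s_j)\exp(NhT_j).$$
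Conjugation by $\exp(NhT_j)$ is the rotation about $T_j$ by the angle $Nh=2\pi/q$. Hence $\delta_{j+p}\equiv\delta_j+2\pi/q$, while $\delta_{j+q}\equiv\delta_j$. It follows that
$$\delta_j\equiv\delta_0+2\pi\bar pj/q. \tag{5.3}$$

To find $\rho$ and $\delta_0$, consider $\Delta_\Theta(\lambda)={\rm tr}\,\Theta^{-1}\Phi(s+\ell,s;\lambda)$. This function is independent of $s$. It is preserved by $S_{i\kappa}$, by (3.2) and the relation $V(s+\ell)=\Theta V(s)\Theta^{-1}$. So by (4.2) it is the same for $X(t)$ as for $X^0$.

Let $e_1,e_2,e_3$ be the standard basis. Choose $U_j\in{\rm SU}(2)$ that rotates $(e_3,e_1)$ to $(T_j,b_j)$. Then $U_{j+1}=\pm U_j\exp(\delta_je_3)\exp(\rho e_1)$ and $U_q=\pm\Theta U_0$. Consequently, with the factors ordered from right to left,
$$\Delta_\Theta(\lambda)=\pm{\rm tr}\prod_{j=0}^{q-1}\exp(-\rho e_1)\exp\big((\lambda h-\delta_j)e_3\big).$$
The coefficient of $e^{-i\lambda\ell/2}$ in this expression is $\pm\cos^q(\rho/2)\exp\big(\frac i2\sum\delta_j\big)$. At time zero, the same computation gives
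$$\Delta_\Theta(\lambda)=\pm2\cos(\pi/N)\cos(\lambda\ell/2). \tag{5.4}$$
Comparing coefficients, we obtain the formula for $\rho$, and also $\sum_{j=0}^{q-1}\delta_j\in2\pi\mathbb Z$. By (5.3), the latter says that $q\delta_0+\pi\bar p(q-1)\in2\pi\mathbb Z$. After a shift of the index, this is (1.5). Part (b) is proved.

### 5.3. Irrational times

Put $\beta=2Nt$, and let $I$ be an interval of length $r\le1/q_k$. Take $\kappa=\kappa_0/r$, where $\kappa_0$ is a large constant depending on $X^0$. By (2.3) and (2.4), the direction $n$ of $\psi_+$ at $z=i\kappa$ satisfies $\oint|T-n|^2\le Cr$.

The map $G^j$ sends $\psi_+$ to a solution at $i\kappa+jN$. Its direction $n_j$ satisfies
$$|T-n_j|(s+j\beta)=|T-n|(s).$$
The points $j\beta$ with $0\le j<q_k$ are separated by at least $P/(2q_k)$ modulo $P$. So the intervals $I-j\beta$ have bounded overlap on the circle, and for one of these $j$,
$$\int_I|T-n_j|^2\le Cr/q_k.$$
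Since $jN+\kappa\le C/r$, the first bound in (2.2) shows that $n_j$ varies by at most $Cq_k^{-1/2}$ on $I$. These two estimates give the bound on the mean oscillation.

Finally, suppose that $T\in H^{1/2}$ on some open interval. By (5.1) and the Lipschitz continuity of $W$, the same holds on all its translates by multiples of $\beta$. These cover the circle, so $T\in H^{1/2}$ globally. Then the energy vanishes by Proposition 2.2, which contradicts (2.4). This completes the proof of Theorem 1.2. ∎

## 6. The path of a corner

Here we prove Theorem 1.3. Let $\mathcal R$ be the reflection $x_2\mapsto-x_2$. The regular polygon is reversible, in the sense that $X^0(-s)=\mathcal RX^0(s)$. This property and the rotational symmetry are both preserved by smooth solutions.

The monodromy $M(0,\lambda)$ is $\pm(\Theta^{-1}\Phi(\ell,0;\lambda))^N$. So (5.4) gives $\mathcal E(iN)=O(N^{-1})$. Let $X$ be a smooth symmetric solution whose initial curve is close enough to $X^0$ that it obeys the same bound. The following estimates are uniform in $t$ and in the choice of $X$.

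Let $I=[-\ell/2,\ell/2]$, and let $n$ be the direction of $\psi_+$ at $iN$. By (2.3) and rotational symmetry, $\int_I|T-n|^2=O(N^{-3})$. By (2.2), $n$ varies by $O(N^{-1})$ on $I$. Thus $\int_I|T-T_I|^2=O(N^{-3})$, where $T_I$ is the mean of $T$ over $I$.

Reversibility makes $T_I$ parallel to $e_2$. Since $|T|=1$, continuity in $t$ gives $T_I=(1-O(N^{-2}))e_2$. Hence
$$\int_I|T-e_2|^2=2\int_I(1-T\cdot e_2)=O(N^{-3}).$$
So on $I$ we have $x_2=s+O(N^{-3})$, while $x_1$ and $x_3$ vary by $O(N^{-2})$. By symmetry, $x_2=x_1\tan(\pi/N)$ at $s=\ell/2$. Therefore $x_1=1+O(N^{-2})$ on $I$. In cylindrical coordinates $(r,\theta,x_3)$, we obtain on the whole curve
$$\begin{gathered}r=1+O(N^{-2}),\qquad\theta=s+O(N^{-3}),\\ \|r_s\|_2+\|\partial_sx_3\|_2=O(N^{-1}),\qquad\|\theta_s-1\|_1=O(N^{-2}).\end{gathered} \tag{6.1}$$
The last bound uses $1-r\theta_s=\frac12|T-e_\theta|^2$.

By Theorem 1.1, two limit points of such approximations at a given time differ by a shift $c$. Both are reversible, so $2c$ is a period of the curve. By (6.1), for large $N$ the only periods are the multiples of $2\pi$, and $c$ is close to $2\pi\mathbb Z$. Hence $c\in2\pi\mathbb Z$, and the approximations converge without shifts.

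Now set
$$u(\xi,\tau)=N^2(1-r+ix_3)\big(\xi/N,\tau/N^2\big).$$
This function is $2\pi$-periodic in $\xi$. By (6.1), $u_\xi$ is bounded in $L^2$.

Let $f$ be smooth and $2\pi$-periodic. We apply (1.4) to a field that equals $\phi=f(N\theta)(1-r+ix_3)\nabla\theta$ near the curve. There ${\rm curl}\,\phi=-f(N\theta)(e_3+ie_r)/r$. By (6.1), the function $A(\tau)=N^2\oint\phi(X)\cdot T\,ds$ satisfies
$$A=\int_0^{2\pi}fu\,d\xi+O\big(N^{-2}\|u\|_\infty\big),$$
$$A_\tau=\oint T\cdot\partial_s\Big(f(N\theta)\frac{e_3+ie_r}r\Big)ds=i\int_0^{2\pi}(f-f'u_\xi)\,d\xi+O(N^{-1}).$$
Taking $f=1$ shows that $u$ is bounded for bounded $\tau$. The time-integrated relations pass to the limit of the smooth approximations.

Taking $f=e^{-ik\xi}$, we see that as $N\to\infty$, each Fourier coefficient of $u$ converges locally uniformly in $\tau$ to that of the solution of
$$u_\tau=i(u_{\xi\xi}+1),\qquad u(\xi,0)=\frac{\pi^2}3-\frac{(\xi-\pi)^2}2\quad(0\le\xi\le2\pi).$$
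The initial value is the limit of the rescaled polygons. The bound on $u_\xi$ makes the convergence uniform in $\xi$. The solution is
$$u=\frac{\pi^2}6+i\tau-\sum_{k\ne0}\frac{e^{ik\xi-ik^2\tau}}{k^2},$$
and setting $\xi=0$ gives (1.6). ∎

## 7. Remaining estimates

We still have to prove Lemma 3.1, Lemma 3.3 and Proposition 2.2.

**Proof of Lemma 3.1.** By (2.2), $\|M\|\le e^{\pi y}\le e^E|\mu|$. This bounds $\Pi_+=(M-\mu^{-1})/(\mu-\mu^{-1})$, and hence $\Pi_-$ and $\Sigma_z$. Furthermore,
$$2i(\Sigma_z-T)\psi_\pm=(\pm1-\sigma_T)\psi_\pm,\qquad\|(\pm1-\sigma_T)\psi_\pm\|=|T\mp n_\pm|\,\|\psi_\pm\|.$$
Decomposing an arbitrary vector with $\Pi_\pm$, we get $|\Sigma_z-T|\le C(|T-n_+|+|T+n_-|)$. Now use (2.3). ∎

**Proof of Lemma 3.3.** We first show that $M(0,\cdot)$ determines the tangent of a curve in $\mathcal K$. This is an instance of Brodskii's criterion for uniqueness in the inverse monodromy problem [1], but a direct argument is short.

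Let $Z,\tilde Z\in\mathcal K$ have the same $M(0,\cdot)$. Fix $s\in[0,2\pi]$, and put
$$D(z)=\tilde\Phi(s,0;z)\,\Phi(s,0;z)^{-1}.$$
This function is entire of exponential type, and it is unitary for real $z$.

For $z=i\kappa$ with $\kappa$ large, we may choose $\psi_\pm(0)=\tilde\psi_\pm(0)$ of norm one. Then $D\psi_\pm(s)=\tilde\psi_\pm(s)$. By (2.1) and (2.3), both $\pm\log\|\psi_\pm(s)\|$ and $\pm\log\|\tilde\psi_\pm(s)\|$ lie between $\kappa s/2-\mathcal E(i\kappa)$ and $\kappa s/2$. Together with the bound on $\Pi_\pm$, this shows that $D(i\kappa)$ is bounded.

Since $D(\bar z)=(D(z)^*)^{-1}$ and $\det D=1$, the function $D$ is bounded on both coordinate axes. By the Phragmén–Lindelöf and Liouville theorems, $D\equiv D(0)=1$. As $s$ was arbitrary, $T=\tilde T$.

Now define
$$Y_Z(s)=\big(Z(s),(M(s,\lambda))_{\lambda\in\mathbb Q}\big)\in\mathbb R^3\times{\rm SU}(2)^{\mathbb Q}.$$
By what we just showed, $Y_Z(s)=Y_{\tilde Z}(\tilde s)$ implies $Z(s+\cdot)=\tilde Z(\tilde s+\cdot)$. In particular, $Y_Z$ is injective modulo the minimal period of $Z$. So the push-forward of the vector measure $T\,ds$ under $Y_Z$ is nonzero.

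By the Stone–Weierstrass theorem, this measure is determined by the observables of $Z$. Thus some observable is nonzero. If all observables of $Z$ and $\tilde Z$ agree, then the images of $Y_Z$ and $Y_{\tilde Z}$ intersect, and the curves differ by a shift. ∎

**Proof of Proposition 2.2.** Mollify $T$ at scale $1/\kappa$. Under either hypothesis, the result is bounded away from zero for large $\kappa$. Let $\nu$ be its normalization to a unit field, and put $g=\kappa|T-\nu|+|\nu_s|$. Then
$$\|g\|_2^2\le C\kappa A_\kappa,\qquad A_\kappa=\kappa\sup_{|h|\le1/\kappa}\|T(\cdot+h)-T\|_2^2.$$
The numbers $A_\kappa$ are bounded. If $T\in H^{1/2}$, then $A_\kappa\to0$, and $T$ has vanishing mean oscillation. So it suffices to show that $\mathcal E(i\kappa)\le CA_\kappa$ for large $\kappa$.

We claim that (1.2) at $z=i\kappa$ has a solution for which $w=n\cdot\nu$ satisfies $1+w\ge c_1>0$ on $s\ge0$, with $c_1$ independent of $\kappa$.

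If $T\cdot e\ge c$, take $n(0)=e(0)$. By (2.1), $n\cdot e$ increases whenever $|n\cdot e|\le c/3$, provided that $\kappa$ is large. So $n\cdot e$ stays positive. Since $\nu\cdot e\ge c/2$, we get $1+w=\frac12|n+\nu|^2\ge c^2/8$.

If $T$ has vanishing mean oscillation, take $n(0)=\nu(0)$. For large $\kappa$, the integral of $g$ over any interval of length $1/\kappa$ is at most $\frac14$. By (2.1), $w_s\ge\kappa(1-w^2)-g$. If $w$ went from $\frac12$ to $0$ over an interval $J$, staying between these values, then
$$-\tfrac12\ge\tfrac34\kappa|J|-\tfrac14(1+\kappa|J|),$$
which is false. So $w>0$, and the claim is proved.

Using (2.1) once more, we have
$$\frac\kappa2|T-n|^2=\partial_s\log(1+w)-\frac{\kappa\,(T-\nu)\cdot(n-T)+(n-\nu)\cdot\nu_s}{1+w}.$$
The numerator is at most $g|T-n|+g^2/\kappa$ in modulus. Hence
$$\frac\kappa4|T-n|^2\le\partial_s\log(1+w)+Cg^2/\kappa.$$
Now $\partial_s\log\|\psi\|=\frac\kappa2-\frac\kappa4|T-n|^2$, and $\log(1+w)$ is bounded. Averaging over many periods gives $\log|\mu(i\kappa)|\ge\pi\kappa-CA_\kappa$, as required. ∎
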